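\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Pz}{\mathbb{P}}
\newcommand{\Ez}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\ip}[1]{\langle#1\rangle}

\begin{document}

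\title[Subnoises and couplings of the SHF]{Subnoises and Couplings of the Stochastic Heat Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The critical $2d$ stochastic heat flow is a black noise: it has no nontrivial classical subnoise. We determine all of its subnoises and all of its couplings with other noises. Every subnoise is the restriction of the flow to a finely open region of the plane, and the area of the region is an isomorphism invariant. Any noise that can be correlated with the flow contains a copy of its restriction to a spacetime region, and contains the entire flow if the coupling is translation invariant. As a corollary, the noise does not depend on the coupling constant.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{SHF formulation}
Gu and Tsai \cite{GT25} proved that the Stochastic Heat Flow (SHF) is a black noise. This means that it has no nontrivial classical subnoise, and it implies that the SHF cannot be correlated with a white noise. In this paper we find all the subnoises of the SHF, and all the ways in which it can be correlated with another noise.

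The SHF was constructed in \cite{CSZ23}. We use the formulation of \cite{Tsa24}: for a fixed $\theta\in\R$, it is a continuous process $Z=(Z_{s,t})_{s\le t}$ of locally finite positive measures on $\R^2\times\R^2$, which we realize on its canonical space. Its law is invariant under the translations of spacetime $\R^3=\R\times\R^2$. Let $\F_{s,t}$ be generated by the $Z_{a,b}$ with $[a,b]\subset[s,t]$. Throughout, probability spaces are standard, $\sigma$-algebras are complete, and $L^2$ spaces are real. The heat kernel on $\R^2$, and convolution with it, are denoted by $\hk_t$.

\subsection{Main results}
Following \cite{Tsi04}, a \emph{continuous product} is a family $\G=(\G_{s,t})_{s<t}$ of $\sigma$-algebras such that $\G_{s,t}$ and $\G_{t,u}$ are independent and generate $\G_{s,u}$. We also write $\G$ for the $\sigma$-algebra that the family generates. A \emph{noise} is a continuous product with a compatible group of time shifts; $\F=(\F_{s,t})$ is an example. A \emph{factor} of $\G$ is a continuous product $\G'$ with $\G'_{s,t}\subset\G_{s,t}$, and a \emph{subnoise} is a factor invariant under the time shifts. An \emph{isomorphism} of continuous products is an isomorphism of measure algebras that matches the $\sigma$-algebras of each interval. We regard it as a unitary operator. An isomorphism of noises must also commute with the time shifts.

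Factors of $\F$ can be produced by restricting the flow. For a closed disc $D\subset\R^2$, let $Z^D_{a,b}$ be the flow killed outside $D$, constructed in Section~\ref{s.killed}. For an open set $O\subset\R^3$, and then for a Borel set $U\subset\R^3$, put
\[
\F_{s,t}(O)=\sigma\big(Z^D_{a,b}:[a,b]\subset[s,t],\ [a,b]\times D\subset O\big),
\qquad
\F_{s,t}(U)=\bigcap_{O\supset U}\F_{s,t}(O).
\]
Different sets can give the same family. To choose a representative, let $Y=(\tau,\zeta)$ be the driftless pure-jump L\'evy process in $\R\times\R^2$ with L\'evy measure
\[
\Pi(\d u,\d x)=u^{-1}e^{-u}\,\hk_{u/2}(x)\,\d u\,\d x,\qquad u>0,
\]
and let $\Pz_z$ be its law when started from $z$. Call $U$ \emph{saturated} if $U=U^*$, where
\[
U^*=\big\{z:\Pz_z[Y_\ell\in U\text{ for all sufficiently small }\ell>0]=1\big\}.
\]
These are the regular open sets of the fine topology of $Y$.

\begin{theorem}\label{t.factor}
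The map $U\mapsto\F(U)$ is an order-preserving bijection from the saturated Borel subsets of $\R^3$ onto the factors of $\F$. The subnoises correspond to the saturated sets of the form $\R\times D$. The only factors invariant under all spacetime translations are the trivial one and $\F$ itself.
\end{theorem}

A \emph{coupling} of $\F$ with a continuous product $\G$ is a realization of both on one probability space such that $(\F_{s,t}\vee\G_{s,t})$ is a continuous product. It is \emph{stationary} if $\R^3$ acts on this space by measure-preserving maps that translate $Z$, with $(u,x)$ carrying $\G_{s,t}$ to $\G_{s+u,t+u}$.

Couplings are described through a spectral representation. Write $Y[\ell,\ell']$ for the closure of $\{Y_r:\ell\le r<\ell'\}$, and define a $\sigma$-finite measure on the compact sets $S\subset\R^3$ by
\begin{equation}\label{e.nu}
\nu=\delta_\emptyset+4\pi\int_{\R^3}\d z\int_0^\infty\d L\,e^{\theta L}\,
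\Ez_z\big[e^{\tau_L-\tau_0};\,Y[0,L]\in\cdot\,\big].
\end{equation}
The set $S=Y[0,L]$ determines $L$ and the path up to time $L$; we set $L=0$ for $S=\emptyset$. Proposition~\ref{p.spectral} identifies $L^2(\F)$ with $L^2(\nu)$. Let $\Lambda_m$ be the operator on $L^2(\F)$ that corresponds to multiplication by $m(S)$. With $S_{s,t}=S\cap([s,t]\times\R^2)$, call a measurable $m$ a \emph{weight} if $0\le m\le1$, $m(\emptyset)=1$, and
\[
m(S)=m(S_{-\infty,t})\,m(S_{t,\infty})\quad\nu\text{-a.e., for each }t.
\]
Examples are $\one\{S\subset U\}$ and $\exp(-\int_0^Lc(Y_\ell)\,\d\ell)$ with $c\ge0$. By Proposition~\ref{p.weight}, every weight is a limit of products of these.

\begin{theorem}\label{t.coupling}
Let $\G$ be any continuous product coupled with $\F$. There are a weight $m$, a saturated set $U$ with $\{m>0\}=\{S\subset U\}$ a.e., and an isomorphism $V$ from $\F(U)$ onto a factor of $\G$, such that
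\begin{equation}\label{e.polar}
\EE[X|\G]=V\Lambda_mX\qquad\text{for all }X\in L^2(\F).
\end{equation}
The triple $(m,U,V)$ is unique, and every weight occurs. If the coupling is stationary, then $m=e^{-aL}$ for some $a\in[0,\infty]$.
\end{theorem}

Thus $\G$ is independent of the SHF in every coupling if and only if the two have no nontrivial factor in common. In a stationary coupling, either $\G$ is independent of $Z$ (the case $a=\infty$), or $\G$ contains an entire SHF $Z'=VZ$, and $Z$ is conditionally independent of $\G$ given $Z'$. The last theorem concerns the isomorphisms.

\begin{theorem}\label{t.iso}
\leavevmode
\begin{enumerate}
\item[(a)] If $U,U'$ are saturated and $\F(U),\F(U')$ are isomorphic, then for a.e.\ $t$ the time-$t$ sections of $U$ and $U'$ have the same area.
\item[(b)] For open $D,D'\subset\R^2$, the noises $\F(\R\times D)$ and $\F(\R\times D')$ are isomorphic if and only if $D$ and $D'$ have the same area.
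\item[(c)] An automorphism of $\F$ that commutes with all spacetime translations is a spatial translation.
\end{enumerate}
\end{theorem}

Together, the theorems list the stationary couplings of two copies of the SHF. Apart from the independent one, they are parametrized by $a\in[0,\infty)$ and a shift in $\R^2$. They also compare different values of $\theta$.

\begin{corollary}
The noises generated by the SHFs with parameters $\theta$ and $\theta'$ are isomorphic for all $\theta,\theta'\in\R$.
\end{corollary}

\begin{proof}
Solve the mollified stochastic heat equation with the same driving noise and the two critical coupling constants $\beta_\eps,\beta'_\eps$ that correspond to $\theta,\theta'$. Each solution converges in law to its SHF \cite[Proposition~1.5]{Tsa24}, and any joint limit point is a stationary coupling. Test both solutions against the same nonzero $g\otimes g'$, with $0\le g,g'\in C_c(\R^2)$. By the Wiener chaos expansion, their covariance has the form $\sum_{k\ge1}(\beta_\eps\beta'_\eps)^{k/2}c_{k,\eps}^2$, so it is at least the smaller of the two variances. The second and fourth moments converge \cite{GQT21}, so the limiting covariance is positive. Hence $a<\infty$ in Theorem~\ref{t.coupling}. By \eqref{e.polar}, $V$ commutes with translations, so its range is a nontrivial translation invariant factor of the second SHF. By Theorem~\ref{t.factor}, $V$ is onto.
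\end{proof}

\subsection{Discussion on blackness}
The results of \cite{GT25} are the classical cases of Theorems~\ref{t.factor} and~\ref{t.coupling}. A continuous product is classical exactly when its spectral sets are finite \cite{Tsi04}. The nonempty spectral sets of $\F(U)$ are the time projections of the sets $S\subset U$, and these are Cantor sets of dimension zero. So no nontrivial factor is classical, and the SHF is independent of white noise in every coupling. For the same reason, it is independent of every noise whose spectral sets are each countable or of positive Hausdorff dimension.

Spacetime white noise, viewed as a noise in time, behaves differently. Every closed subspace of $L^2(\R^2)$ gives a subnoise, every symmetric set of frequencies gives a translation invariant one, and the restrictions to nonempty open sets are all isomorphic. For the SHF, the time-indexed noise alone recovers the spatial regions and their areas.

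Open sets do not suffice in Theorem~\ref{t.factor}. A fixed point is a.e.\ not in $S$, so removing small enough balls around a dense sequence leaves a closed nowhere dense $U$ with $\F(U)$ nontrivial. We do not know whether Theorem~\ref{t.iso}(b) extends to all saturated sets.

\subsection{Some related literature}
Black noises were introduced in \cite{TV98}; see \cite{Tsi04} for the general theory, including spectral sets and couplings (called joinings there). Caravenna and Donadini \cite{CD25} obtained the independence of the SHF from its driving disorder through noise sensitivity. Himwich and Parekh \cite{HP24} proved that the directed landscape is black, and that it is independent of white noise in every coupling. Clark and Tsai \cite{CT25} coupled different values of $\theta$ by a conditional Gaussian multiplicative chaos.

Factors indexed by planar regions have been constructed for percolation \cite{SS11}, the Brownian web \cite{EF16}, and the directed landscape \cite{GGH26}. The last paper conjectures that the SHF likewise factorizes over boxes in $\R^3$, and this is a by-product of Sections~\ref{s.killed} and~\ref{s.area}. Our subject is the converse, that there are no other factors. The statements on stationary couplings parallel Rudolph's minimal self-joinings in ergodic theory \cite{Rud79}.

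The proofs borrow several ideas. Lemma~\ref{l.taylor} adapts the Taylor expansion of \cite{GT25}, and Section~\ref{s.lindeberg} adapts the Lindeberg argument of \cite{Tsa24}. The process $Y$ is a variant of the spacetime Dickman subordinator, whose role in the second moment was found in \cite{CSZ19}. Building tensor products from random sets goes back to Tsirelson and Liebscher \cite{Tsi04,Lie09}. The appendix follows the classical theory of multiplicative functionals \cite{BG68}.

\section{Proof of Theorem~\ref{t.factor}}

\subsection{Properties of the SHF}\label{s.shf}
The mean of $Z_{s,t}$ is the heat kernel $\hk_{t-s}$. Let $W=Z-\EE Z$. We take the following from \cite{Tsa24}; see also \cite[Section~2]{GT25}.

First, for $n\le4$, the measures $\EE Z_{s,t}^{\otimes n}$ and $\EE W_{s,t}^{\otimes n}$ have nonnegative densities, which are kernels of bounded operators on $L^2(\R^{2n})$. In particular $Z_{s,t}(g\otimes g')\in L^4$ is defined for $g,g'\in L^2(\R^2)$. With $\mathsf j(u)=\int_0^\infty u^{L-1}e^{\theta L}\,\d L/\Gamma(L)$,
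\begin{equation}\label{e.cov}
\EE\prod_{i=1}^2W_{s,t}(g_i\otimes g_i')
=\int_{s<a<b<t}\!\!\d a\,\d b\int_{\R^4}\!\d y\,\d y'\,4\pi\,\mathsf j(b-a)\,\hk_{\frac{b-a}2}(y-y')\prod_{i=1}^2\hk_{a-s}g_i(y)\,\hk_{t-b}g'_i(y').
\end{equation}

Second, flows can be composed. Let $A_1,\dots,A_k$ each be $Z$, $W$ or the heat kernel, over consecutive intervals. For finite rank operators $B_i$ on $L^2(\R^2)$, define $\ip{g,A_1B_1A_2\cdots B_{k-1}A_kg'}$ by multilinearity. By independence, the mixed fourth moments of such variables are matrix elements of products of the moment operators and tensor products of the $B_i$. Hence the definition extends to bounded $B_i$, and is continuous in $L^4$ under bounded strong convergence. For convolution operators this is the regularized product of \cite{Tsa24}. The Chapman--Kolmogorov axiom therefore says that $Z_{s,u}(g\otimes g')=\ip{g,Z_{s,t}Z_{t,u}g'}$, that is,
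\begin{equation}\label{e.ck}
Z_{s,u}(g\otimes g')=\sum_jZ_{s,t}(g\otimes e_j)\,Z_{t,u}(e_j\otimes g')
\end{equation}
for any orthonormal basis $(e_j)$.

Third, by \cite[Lemma~3.1]{Tsa24}, in the form used in \cite[Section~2.3.1]{GT25}, for $s<t$ and $g,g'\in C_c(\R^2)$ there is $C$ such that
\begin{equation}\label{e.fourth}
\EE\ip{g,Z_{s,a}W_{a,b}Z_{b,t}\,g'}^4\le C(b-a)^{5/4},\qquad s\le a<b\le t.
\end{equation}

\subsection{Taylor expansion}
Let $\cI_n$ be the set of dyadic intervals of length $2^{-n}$. For $I=[a,b]$, put $\Delta_IX=X-\EE[X|\F_{-\infty,a}\vee\F_{b,\infty}]$. Call $X\in L^3(\F_{s,t})$ \emph{tame} if
\[
\sum_{I\in\cI_n}\|\Delta_IX\|_3^3\longrightarrow0 .
\]
A Lipschitz function $h$ of a vector $X$ of tame variables is tame, since $\|\Delta_Ih(X)\|_3\le2\|h(X)-h(X-\Delta_IX)\|_3$. By Cauchy--Schwarz, $X$ is tame if
\begin{equation}\label{e.tame}
\sum_{I\in\cI_n}\|\Delta_IX\|_2^2\le Cn,\qquad \sum_{I\in\cI_n}\|\Delta_IX\|_4^4\le C2^{-n/4}.
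\end{equation}
We identify $L^2(\F_{s,u})=L^2(\F_{s,t})\otimes L^2(\F_{t,u})$ by multiplication.

\begin{lemma}\label{l.taylor}
Let $\cR_{s,t}\subset L^2(\F_{s,t})$ be closed subspaces that contain $1$ and satisfy $\cR_{s,u}=\cR_{s,t}\otimes\cR_{t,u}$. Then $\cR_{s,t}$ contains the $L^2$ space of the $\sigma$-algebra generated by its tame elements.
\end{lemma}

\begin{proof}
It suffices to show that $h(X)\in\cR_{s,t}$ when $X$ is a vector of $k$ tame elements and $h\in C_c^\infty(\R^k)$. Partition $[s,t]$ by the points of $2^{-n}\Z$. For $I$ in the partition, let $P_I$ be the projection onto $\cR_I$ in the tensor factor $L^2(\F_I)$. These projections commute, and their product $P$ is the projection onto $\cR_{s,t}$. With $X'=X-\Delta_IX$, write
\[
h(X)=h(X')+\nabla h(X')\cdot\Delta_IX+r_I,\qquad |r_I|\le C\min(|\Delta_IX|,|\Delta_IX|^2).
\]
The operator $P_I$ fixes $X$, and it fixes and commutes with functions of the noise outside $I$. So it fixes the first two terms, and
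\[
\|(1-P)h(X)\|_2^2\le\sum_I\|(1-P_I)h(X)\|_2^2\le\sum_I\|r_I\|_2^2\le C\sum_I\|\Delta_IX\|_3^3\longrightarrow0.\qedhere
\]
\end{proof}

\subsection{Spectral representation}
The letters $\sigma,\sigma',\dots$ will denote jump times of $Y$. The increment $Y_\ell-Y_0$ has density $u^{\ell-1}e^{-u}\hk_{u/2}(x)/\Gamma(\ell)$. The number $J_\delta(\ell)$ of jumps of $\tau$ in $(0,\ell)$ that exceed $\delta$ is Poisson with mean $\ell\lambda_\delta$, where $\lambda_\delta=\int_\delta^\infty e^{-u}u^{-1}\d u\sim\log(1/\delta)$.

Almost every nonempty $S$ is the graph of a continuous function on a Cantor set of times, and a fixed time is a.e.\ not in that set. The gaps of $S$ are the jumps of $Y$, and the right endpoints of the gaps are dense in $S$. Since $J_\delta(\ell)/\lambda_\delta\to\ell$, the set determines $L$ and the path. Let $\alpha(S)$ and $\omega(S)$ be the earliest and latest points of $S$. By \eqref{e.nu},
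\begin{equation}\label{e.ends}
\nu(\alpha\in\d z,\ \omega\in\d z')=4\pi\,\mathsf j(u)\,\hk_{u/2}(x)\,\d z\,\d z',\qquad z'-z=(u,x).
\end{equation}
Convergence in measure will refer to a probability measure equivalent to $\nu$.

The compensation formula for the jumps of $Y$ has two consequences that we use often.
\begin{enumerate}
\item[(Y1)] For every $z$, $\Pz_z$-a.s., no piece $Y[\sigma,\sigma']$ lies in a given $\nu$-null set. This uses that $\Pi$ has a density. For $\nu$-a.e.\ $S$, the same holds for $Y[0,\sigma]$ and $Y[\sigma,L]$.
\item[(Y2)] A predictable set of times with zero Lebesgue measure a.s.\ contains no jump time.
\end{enumerate}
For rational $r$, the times $\ell>r$ with $Y_{\ell-}\notin U$, up to the first exit from $U$ after $r$, form a countable predictable set. So by (Y2), a piece of $Y$ lies in a Borel set $U$ a.s.\ exactly when the path stays in $U$; left limits can be ignored. With (Y1), this gives
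\begin{equation}\label{e.mono}
\{S\subset U\}\subset\{S\subset U'\}\ \text{ a.e.}\quad\Longrightarrow\quad U^*\subset U'^*.
\end{equation}

Let $\nu_{s,t}$ be the restriction of $\nu$ to $\{S=S_{s,t}\}$, and write $\hk(z)=\hk_u(x)$ for $z=(u,x)$. Put $\kappa(S,S')=\hk(\alpha(S')-\omega(S))$ if both sets are nonempty, and $\kappa=1$ otherwise. Note that $e^u\,\Pi(\d u,\d x)=4\pi\,\hk_u(x)^2\,\d u\,\d x$. Applying the compensation formula to the jump over time $t$, we find that $S\mapsto(S_{s,t},S_{t,u})$ carries $\nu_{s,u}$ to $\kappa^2\,\nu_{s,t}\otimes\nu_{t,u}$. We may therefore identify $L^2(\nu_{s,t})\otimes L^2(\nu_{t,u})$ with $L^2(\nu_{s,u})$, associatively, by
\begin{equation}\label{e.tensor}
(f\otimes f')(S)=f(S_{s,t})\,f'(S_{t,u})\big/\kappa(S_{s,t},S_{t,u}).
\end{equation}
Finally, let $k_{s,t}(S)$ be the operator on $L^2(\R^2)$ with kernel $\hk_{t-s}(x-x')$ if $S=\emptyset$, and otherwise
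\[
k_{s,t}(x,x';S)=\hk\big(\alpha(S)-(s,x)\big)\,\hk\big((t,x')-\omega(S)\big).
\]

\begin{proposition}\label{p.spectral}
There is a unitary $X\mapsto\hat X$ from $L^2(\F)$ onto $L^2(\nu)$ that maps $L^2(\F_{s,t})$ onto $L^2(\nu_{s,t})$, respects tensor products, and sends
\begin{equation}\label{e.hat}
1\mapsto\one\{S=\emptyset\},\qquad Z_{s,t}(g\otimes g')\mapsto\ip{g,k_{s,t}(S)g'}\,\one\{S=S_{s,t}\}.
\end{equation}
It commutes with translations. Tame variables are dense in each $L^2(\F_{s,t})$.
\end{proposition}

\begin{proof}
Let $\cE_{s,t}$ be the closed span of $1$ and the $Z_{s,t}(g\otimes g')$. By \eqref{e.cov} and \eqref{e.ends}, the rule \eqref{e.hat} is an isometry on $\cE_{s,t}$. Taking tensor products gives an isometry on $\bigotimes_{I\in\pi}\cE_I$ for each partition $\pi$ of $[s,t]$. By \eqref{e.ck} these spaces increase under refinement. The isometries are consistent, because the semigroup property of $\hk$ gives
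\[
k_{s,t}(S_{s,t})\,k_{t,u}(S_{t,u})=\kappa(S_{s,t},S_{t,u})\,k_{s,u}(S).
\]
So we have an isometry on the closure $\cR_{s,t}$ of their union, and $\cR_{s,u}=\cR_{s,t}\otimes\cR_{t,u}$. It sends $\Delta_IX$ to $\hat X\,\one\{S_I\ne\emptyset\}$.

We check \eqref{e.tame} for $X=Z_{s,t}(g\otimes g')$ with $g,g'\in C_c(\R^2)$. The second bound follows from \eqref{e.fourth}. The first sum equals $\int\hat X^2N_n\,\d\nu$, where $N_n$ counts the $I\in\cI_n$ with $S_I\neq\emptyset$. With $\delta=2^{-n}$, the count $N_n$ is at most $2J_\delta(L)+2$ plus $\delta^{-1}$ times the sum of the jumps of $\tau$ not exceeding $\delta$. Hence $\Ez_zN_n^2\le Cn^2(1+L)^2$. Moreover $\Pz_z[\tau_L-\tau_0\le t-s]\le(t-s)^L/\Gamma(L+1)$, and $|\hat X|\le\|g'\|_\infty|\hk_{a-s}g(y)|$ when $\alpha(S)=(a,y)$. Cauchy--Schwarz gives
\[
\int\hat X^2N_n\,\d\nu\le Cn\int_0^\infty e^{\theta L}(1+L)\Big(\frac{(t-s)^L}{\Gamma(L+1)}\Big)^{1/2}\d L\le Cn .
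\]
So the generators of $\F_{s,t}$ are tame, tame variables are dense, and $\cR_{s,t}=L^2(\F_{s,t})$ by Lemma~\ref{l.taylor}.

It remains to show that the isometry is onto. Its range is invariant under multiplication by $\one\{S_I=\emptyset\}$. Take disjoint intervals $A<A'$ in $[s,t]$, partition them finely, and take cells $I\subset A$ and $I'\subset A'$. Let $a$ be the left endpoint of $I$ and $b$ the right endpoint of $I'$. The range contains the image of $Z_{a,b}(g\otimes g')$ multiplied by $\one\{S_I\neq\emptyset,\,S_{I'}\neq\emptyset\}$. Sum over $I,I'$ and refine the partitions. By dominated convergence, the range contains
\[
(\one_A\otimes g)(\alpha(S))\,(\one_{A'}\otimes g')(\omega(S)).
\]
Hence it contains every function of $(\alpha,\omega)$ in $L^2(\nu_{s,t})$. By \eqref{e.tensor}, it contains every $L^2$ function of the endpoints of the pieces $S_I$, $I\in\pi$. As $\pi$ is refined these endpoints determine $S$, so the range is everything. The maps for different $[s,t]$ are consistent and extend to $L^2(\F)$.
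\end{proof}

\subsection{Reduction to weights}
The next lemma is the key step. It assumes only that an operator is local in time, and concludes that it is also local in space. The reason is that $S$ has no isolated points, so its first point can be read both from an arbitrarily short initial piece and from the rest.

\begin{lemma}\label{l.local}
Let $K$ be a self-adjoint operator on $L^2(\F)$ with $0\le K\le1$ and $K1=1$. Suppose that $K$ preserves each $L^2(\F_{s,t})$, and that its restrictions satisfy $K_{s,u}=K_{s,t}\otimes K_{t,u}$. Then $K=\Lambda_m$ for a weight $m$.
\end{lemma}

\begin{proof}
Fix $s<t$ and work in $L^2(\nu_{s,t})$, on the event $S\ne\emptyset$. Let $I$ run over the partition of $[s,t]$ by $2^{-n}\Z$, and let $I^+$ be the part of $[s,t]$ after $I$. View $K_I$ and $K_{I^+}$ as acting on the corresponding tensor factors. Let $Q_I$ be multiplication by $\one\{\alpha(S)\in I\times\R^2\}$. This operator projects onto the constants before $I$, and onto their orthogonal complement in $I$. Since $K$ is self-adjoint and fixes $1$, all these operators commute, for all $n$. Put
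\[
A_n=\sum_IQ_IK_I,\qquad B_n=\sum_IQ_IK_{I^+},\qquad\text{so that}\quad K=A_nB_n .
\]
As $0\le K\le1$, the sequence $A_n$ increases and $B_n$ decreases. They have strong limits $A$ and $B$, and $K=AB$.

Take a bounded continuous $f$ on $\R^3$, with the convention $f(\alpha(\emptyset))=0$, and consider the multiplication operators
\[
F=f(\alpha(S))=\sum_IQ_I\,f(\alpha(S_I)),\qquad F_n=\sum_IQ_I\,f(\alpha(S_{I^+})).
\]
Operators on different tensor factors commute, so $F$ commutes with $B_n$ and $F_n$ commutes with $A_n$. Since $\alpha(S)$ is not isolated in $S$, we have $F_n\to F$ strongly. Hence $F$ commutes with $B$, with $A$, and with $K$.

Applying this on $[r,t]$, we see that $K_{s,t}=K_{s,r}\otimes K_{r,t}$ commutes with $f(\alpha(S_{r,t}))$ for every $r\in(s,t)$. The points $\alpha(S_{r,t})$ with rational $r$ are dense in $S$, so they determine it. Thus $K_{s,t}$ commutes with $L^\infty(\nu_{s,t})$, and is a multiplication operator. The multipliers for different intervals are consistent, and by \eqref{e.tensor} they form a weight.
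\end{proof}

The following description of weights is proved in Appendix~\ref{s.weights}.

\begin{proposition}\label{p.weight}
For every weight $m$ there are a Borel set $U$ and Borel functions $c_n\ge0$ such that, $\nu$-a.e., $\{m>0\}=\{S\subset U\}$ and
\[
m(S)=\one\{S\subset U\}\lim_{n\to\infty}\exp\Big(-\int_0^Lc_n(Y_\ell)\,\d\ell\Big).
\]
If $m$ takes only the values $0$ and $1$, then $U$ can be taken saturated. If $m$ is translation invariant, then $m=e^{-aL}$ for some $a\in[0,\infty]$.
\end{proposition}

\subsection{Killed flows}\label{s.killed}
Fix a closed disc $D$ and $g,g'\in C_c(\R^2)$. Let $I_1,\dots,I_N$ be the partition of $[s,t]$ by $2^{-n}\Z$, and put
\[
X_n=\ip{g,Z_{I_1}\one_DZ_{I_2}\cdots\one_DZ_{I_N}g'}.
\]
Let $\gamma$ be the path that passes through $(s,x)$, $S$ and $(t,x')$, and is filled in by independent Brownian bridges. By \eqref{e.tensor} and \eqref{e.hat},
\[
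\hat X_n(S)=\int_{\R^4}\d x\,\d x'\,g(x)\,k_{s,t}(x,x';S)\,g'(x')\,\Pz\big[\gamma_r\in D\text{ for }r\in2^{-n}\Z\cap(s,t)\big].
\]
By dominated convergence, $X_n$ has a limit in $L^2$, which we define to be $Z^D_{s,t}(g\otimes g')$. Its transform is $\ip{g,k^D_{s,t}(S)g'}$, where $k^D_{s,t}$ is $k_{s,t}$ multiplied by the probability that all the bridges stay in $D$. This corresponds to restricting the polymer measure of \cite{CM24} to paths in $D$. We need three facts.

\emph{(i) The kernel $k^D_{s,t}$ vanishes unless $S\subset[s,t]\times D$. It is positive if $S\subset(s,t)\times D^\circ$ and $x,x'\in D^\circ$.} The first claim holds because gap endpoints are dense in $S$. For the second, each bridge stays in the convex set $D$ with positive probability. A bridge of duration $u$ leaves it with probability at most $Ce^{-c/u}$, and the durations are summable.

\emph{(ii) The variable $Z^D_{s,t}(g\otimes g')$ is tame.} Its transform is dominated by that of $X=Z_{s,t}(|g|\otimes|g'|)$, which gives the first bound in \eqref{e.tame}. For the second, let $I$ be dyadic and $n$ large, and write $Z_{I_j}=\hk_{|I_j|}+W_{I_j}$ for the $I_j\subset I$. Then $\Delta_IX_n$ is the sum of the terms that contain at least one $W$. Its fourth moment is a sum of integrals of products of nonnegative kernels, the test functions, and factors $\one_D$. Replacing $\one_D$ by $1$ and $g,g'$ by $|g|,|g'|$ gives $\|\Delta_IX_n\|_4\le\|\Delta_IX\|_4$. Now use Fatou's lemma.

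\emph{(iii) Let $\cE^D_{s,t}$ be the closed span of the $Z^D_{s,t}(g\otimes g')$. Then $\cE^D_{s,u}\subset\cE^D_{s,t}\otimes\cE^D_{t,u}$.} Conditioning on $\gamma_t$ gives $\kappa\,k^D_{s,u}(S)=k^D_{s,t}(S_{s,t})\,k^D_{t,u}(S_{t,u})$. If $f\in L^2(\nu_{s,t})$ is orthogonal to $\cE^D_{s,t}$, then $\int\nu(\d S)\,\d x\,f(S)g(x)k^D_{s,t}(x,y;S)=0$ for a.e.\ $y$. By Fubini's theorem, which applies because $k^D\le k$, every $f\otimes f'$ is orthogonal to $\cE^D_{s,u}$. The same holds with the two intervals exchanged.

\begin{proposition}\label{p.region}
For every Borel $U\subset\R^3$, the family $\F(U)$ is a factor, and $L^2(\F_{s,t}(U))$ is the space $H_{s,t}(U)$ of those $X\in L^2(\F_{s,t})$ for which $\hat X$ vanishes a.e.\ outside $\{S\subset U\}$.
\end{proposition}

\begin{proof}
By \eqref{e.tensor}, $H_{s,u}(U)=H_{s,t}(U)\otimes H_{t,u}(U)$, so it suffices to prove the second claim. First take an open set $O$. By (i), (ii) and Lemma~\ref{l.taylor}, $L^2(\F_{s,t}(O))\subset H_{s,t}(O)$. By (iii), $\F(O)$ is a factor, so Lemma~\ref{l.local} shows that $\EE[\,\cdot\,|\F(O)]=\Lambda_m$ for a weight $m$ with values in $\{0,1\}$. By (i), $m=1$ a.e.\ on $\{S\subset(a,b)\times D^\circ\}$ whenever $[a,b]\times D\subset O$. A fine dyadic partition cuts a.e.\ $S\subset O$ into pieces of this kind, with $D$ from a countable family of discs. Hence $m=1$ a.e.\ on $\{S\subset O\}$, which is the reverse inclusion.

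For Borel $U$, choose a point of $S\setminus U$ measurably on $\{S\not\subset U\}$. Under a probability equivalent to $\nu$, the law of this point is carried by a countable union of compact sets $C_j\subset U^c$. Then $\{S\subset U\}=\bigcap_j\{S\subset C_j^c\}$ a.e. Therefore $H_{s,t}(U)=\bigcap_{O\supset U}H_{s,t}(O)=L^2(\F_{s,t}(U))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.factor}]
Let $\G$ be a factor of $\F$. The projection $K=\EE[\,\cdot\,|\G]$ satisfies the assumptions of Lemma~\ref{l.local}. So $K=\Lambda_m$, and $m$ takes values in $\{0,1\}$. By Proposition~\ref{p.weight}, $m=\one\{S\subset U\}$ with $U$ saturated, and by Proposition~\ref{p.region}, $\G=\F(U)$. By \eqref{e.mono}, saturated sets satisfy $\F(U)\subset\F(U')$ if and only if $U\subset U'$. This proves the bijection. It commutes with translations, which gives the remaining claims.
\end{proof}

\section{Proof of Theorem~\ref{t.coupling}}

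\subsection{Weights give Markov operators}
An operator between $L^2$ spaces is \emph{Markov} if it preserves positivity, constants and expectations. Markov operators and their tensor products are contractions in every $L^p$.

\begin{lemma}\label{l.markov}
For every weight $m$, the operator $\Lambda_m$ is Markov.
\end{lemma}

\begin{proof}
Only positivity is in question. The set $\mathcal M$ of functions $0\le m\le 1$ for which $\Lambda_m$ preserves positivity is closed under products, averages and limits in measure. It contains each $\one\{S\subset U\}$, which gives a conditional expectation by Proposition~\ref{p.region}. By Proposition~\ref{p.weight}, it suffices to show that $\exp(-\int_0^Lc(Y_\ell)\,\d\ell)\in\mathcal M$ for Borel $c\ge0$. Since $Y$ spends no time in a given Lebesgue null set, we may assume $c\in C_c(\R^3)$.

Let $\delta=2^{-n}$, and let $(\eta_I)_{I\in\cI_n}$ be independent standard exponential variables. Let $O$ be the complement of $\bigcup_I\{z\in I\times\R^2:c(z)\ge\lambda_\delta\eta_I\}$. Averaging $\one\{S\subset O\}$ over $\eta$ gives
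\begin{equation}\label{e.slabs}
\exp\Big(-\lambda_\delta^{-1}\sum_{I\in\cI_n:\,S_I\neq\emptyset}\max_{S_I}c\Big)\in\mathcal M .
\end{equation}
The number $N_n(\ell)$ of intervals met by $Y[0,\ell]$ is one plus the number of jumps in $(0,\ell)$ that pass over a point of $\delta\Z$. Every jump larger than $\delta$ does so. If $\tau_0$ is uniform on a unit interval, a jump of size $u\le\delta$ does so with probability $u/\delta$, so these jumps contribute at most $\ell$ in expectation. Hence $N_n(\ell)/\lambda_\delta\to\ell$ in measure. Now $S$ is the graph of a uniformly continuous function, and $c(Y)$ is bounded with countably many discontinuities. So the exponent in \eqref{e.slabs} converges in measure to $-\int_0^Lc(Y_\ell)\,\d\ell$.
\end{proof}

\subsection{Lindeberg exchange}\label{s.lindeberg}
Let $TX=\EE[X|\G]$ for $X\in L^2(\F)$. By the definition of a coupling, $T$ restricts to Markov operators $T_{s,t}:L^2(\F_{s,t})\to L^2(\G_{s,t})$ with $T_{s,u}=T_{s,t}\otimes T_{t,u}$. Lemma~\ref{l.local} applies to $T^*T$, so $T^*T=\Lambda^2$, where $\Lambda=\Lambda_m$ for a unique weight $m$. Proposition~\ref{p.weight}, applied to the weight $\one\{m>0\}$, gives a saturated $U$ with $\{m>0\}=\{S\subset U\}$. The closure of the range of $\Lambda$ is then $L^2(\F(U))$. The polar decomposition reads $T=V\Lambda$, for a unique linear isometry $V:L^2(\F(U))\to L^2(\G)$. We must show that $V$ comes from a map of measure algebras.

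We claim that $TX$ and $\Lambda X$ have the same law for tame $X\in L^2(\F_{s,t})$. Let $I_1,\dots,I_N$ be the partition of $[s,t]$ by $2^{-n}\Z$, and put
\[
X_j=\big(T_{I_1}\otimes\dots\otimes T_{I_j}\otimes\Lambda_{I_{j+1}}\otimes\dots\otimes\Lambda_{I_N}\big)X .
\]
Thus $X_0=\Lambda X$ and $X_N=TX$. Fix $j$, let $I=I_j$, and let $\mathcal H$ be generated by the $\G_{I_i}$ with $i<j$ and the $\F_{I_i}$ with $i>j$. Apply the operators of the intervals other than $I$ to $X-\Delta_IX$ and to $\Delta_IX$. The first result is an $\mathcal H$-measurable variable $X'$. The second is an $\mathcal H$-measurable random element $\Xi$ of $L^2(\F_I)$, orthogonal to the constants. We have
\[
X_j=X'+T_I\Xi,\qquad X_{j-1}=X'+\Lambda_I\Xi .
\]
Given $\mathcal H$, both increments have mean zero, and they have the same variance because $T_I^*T_I=\Lambda_I^2$. By Lemma~\ref{l.markov}, both have $L^3$ norm at most $\|\Delta_IX\|_3$. Expanding the exponential to second order and summing over $j$ gives, for $r\in\R$,
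\[
\big|\EE e^{\mathrm irTX}-\EE e^{\mathrm ir\Lambda X}\big|\le\frac{|r|^3}3\sum_j\|\Delta_{I_j}X\|_3^3\longrightarrow0 .
\]
This proves the claim.

By density, $VX$ and $X$ have the same law for every $X\in L^2(\F(U))$. By linearity, $V$ also preserves joint laws. Applied to the pair $(X,h(X))$, this shows that $Vh(X)=h(VX)$ for bounded Borel $h$. So $V$ is an embedding of measure algebras. It maps $\F_{s,t}(U)$ into $\G_{s,t}$, and its image is therefore a factor of $\G$. This proves \eqref{e.polar}.

Conversely, let $m$ be a weight. By Lemma~\ref{l.markov}, the formula $\EE[X(Z)X'(Z')]=\EE[X\Lambda_mX']$ defines a joint law for two copies $Z,Z'$ of the SHF. Since $\Lambda_m$ is a tensor product over time intervals, this is a coupling, and its weight is $m$. Finally, in a stationary coupling $T^*T$ commutes with translations, so $m=e^{-aL}$ by Proposition~\ref{p.weight}. \qed

\section{Proof of Theorem~\ref{t.iso}}

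\subsection{Reduction to a point map}
Let $V$ be an isomorphism from $\F(U)$ onto $\F(U')$, with $U,U'$ saturated. By Theorem~\ref{t.factor}, the projections onto the factors of $\F(U)$ are multiplication operators. They include $\one\{S\subset O\}$ for all open $O$, so they generate the algebra of all multiplication operators on $\{S\subset U\}$. Since $V$ maps factors to factors, it conjugates this algebra onto the one for $U'$. By von Neumann's theorem on point realizations, there is a bijection $\Phi:\{S\subset U\}\to\{S\subset U'\}$, defined modulo null sets and preserving them, such that $V^{-1}fV=f\circ\Phi$.

Because $V$ fixes $1$ and respects tensor products, $\Phi(\emptyset)=\emptyset$ and $\Phi(S)_{s,t}=\Phi(S_{s,t})$ a.e. In particular, $S$ and $\Phi(S)$ have the same time projection. So $\Phi(S)=Y'[0,L]$ for a path $Y'$ with the same $\tau$ and $L$. We have $\alpha(\Phi(S))=\alpha(\Phi(Y[0,\sigma]))$ for every jump time $\sigma<L$. By Blumenthal's zero-one law, $\alpha(\Phi(S))=\phi(\alpha(S))$ for a Borel map $\phi$ that preserves the time coordinate. Applying this to pieces of $S$ gives
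\begin{equation}\label{e.point}
Y'_\sigma=\phi(Y_\sigma),\qquad Y'_{\sigma-}=\omega\big(\Phi(Y[0,\sigma])\big).
\end{equation}
On $\{S\subset U\}$, the law of $\alpha(S)$ is equivalent to Lebesgue measure on $U$, and the same reasoning applies to $\Phi^{-1}$. Hence $\phi:U\to U'$ is a bijection modulo Lebesgue null sets that preserves them.

\subsection{Area}\label{s.area}
For (a), it suffices to show that the Jacobian $\rho$, defined by $|\phi(A)|=\int_A\rho$, equals $1$. By symmetry, we only need $\rho\le1$. Suppose that $E=\{\rho\ge1+\eta\}$ has positive measure for some $\eta>0$, and let $E'=\phi(E)$. For $r>0$, let $N^\delta(S)$ count the jumps $(u,x)$ of the path of $S$ that land in $E'$ and satisfy $\delta<u<1$ and $|x|^2<ru$. We estimate this count in two ways. In each, the compensator is $O(\log\frac1\delta)$, so it differs from the count by a martingale of size $O(\sqrt{\log(1/\delta)})$.

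The set $\{\delta<u<1,\ |x|^2<ru\}$ has $\Pi$-measure asymptotic to $(1-e^{-r})\log\frac1\delta$. The normalized restriction of $\Pi$ to it is an approximate identity. Since $Y_\ell$ has a density,
\begin{equation}\label{e.count}
\frac{N^\delta(S)}{\log(1/\delta)}\longrightarrow(1-e^{-r})\int_0^L\one_{E'}(Y_\ell)\,\d\ell\qquad\text{in measure.}
\end{equation}
On the other hand, by \eqref{e.point}, $N^\delta(\Phi(S))$ counts the jumps of $Y$ that land at a point $z\in E$ with $\phi(z)-Y'_{\sigma-}\in\{\delta<u<1,\ |x|^2<ru\}$, and $Y'_{\sigma-}$ is predictable. The density of $\Pi$ is at most $1/(\pi u^2)$, and $\phi$ preserves time. After the change of variables $z\mapsto\phi(z)$, the rate of such jumps is at most
\[
\frac1{1+\eta}\int_\delta^1\frac{\pi ru}{\pi u^2}\,\d u=\frac{r}{1+\eta}\log\frac1\delta .
\]
Convergence in measure is preserved by $\Phi$. So for a.e.\ $S\subset U'$, the limit in \eqref{e.count} is at most $rL/(1+\eta)$. Letting $r\to0$ gives
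\[
\frac1L\int_0^L\one_{E'}(Y_\ell)\,\d\ell\le\frac1{1+\eta}\qquad\text{for a.e.\ nonempty }S\subset U'.
\]
But if $Y_0$ is uniform on a bounded subset of $E'$ of positive measure and $L\to0$, then the left side tends to $1$ in probability, by the $L^1$ continuity of translations. Also $Y[0,L]\subset U'$ with probability tending to $1$. This contradiction proves (a).

For (b), let $O=\R\times D$. By Theorem~\ref{t.factor} and \eqref{e.mono}, $O^*$ is the saturated set with $\F(O)=\F(O^*)$. Clearly $O\subset O^*$. The set $O^*\setminus O$ is null, because $\Pz_z[Y_\ell\in O]\to\one_O(z)$ in $L^1_{\mathrm{loc}}$ as $\ell\to0$. So (a) shows that equal areas are necessary.

Suppose that $|D|=|D'|>0$. Write each set as a union of infinitely many closed dyadic squares with disjoint interiors, and lay their areas consecutively along $[0,|D|)$. The common refinement of these two partitions cuts each area into finitely many dyadic rational parts. After subdividing accordingly, we have $D=\bigcup_iQ_i$ and $D'=\bigcup_i(Q_i+b_i)$, both unions of dyadic squares with disjoint interiors.

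Each coordinate of $\zeta$ has L\'evy exponent $\log(1+k^2/4)$, and $\int_\R\d k/(1+\log(1+k^2/4))=\infty$. By the Kesten--Bretagnolle criterion \cite[Theorem~II.16]{Ber96}, it misses a given point from a.e.\ starting point. So a.e.\ $S$ avoids the sets $\R\times\partial Q_i$, and Proposition~\ref{p.region} gives
\[
\F(\R\times D)=\F\Big(\bigcup_i\R\times Q_i^\circ\Big)=\bigvee_i\F(\R\times Q_i^\circ).
\]
The second equality holds because the cylinders that define $\F(O)$ are connected. The factors on the right are independent: by Proposition~\ref{p.region}, disjoint regions carry orthogonal spaces of mean-zero variables. The same decomposition holds for $D'$. Translating the $i$th factor by $b_i$ defines the required isomorphism.

\subsection{Automorphisms}
In (c), the map $\phi$ commutes a.e.\ with each translation, so $\phi(z)=z+(0,b)$ a.e.\ for some $b\in\R^2$. After composing $V$ with a spatial translation, \eqref{e.point} shows that $\Phi$ is the identity. Then $V$ commutes with all multiplications, and is itself multiplication by a function $m$ with values $\pm1$. This function is multiplicative over time intervals, and we may take it to be translation invariant. We show that $m=1$.

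Under $\Pz_0$, cut the path at the jumps of $\tau$ larger than $\delta$. Up to translation the pieces are i.i.d., and they are independent of these jumps. Let $c_\delta$ be the mean of $m$ on one piece. Fix $\delta_0$, and let $S_0$ be the first piece at level $\delta_0$. For $\delta<\delta_0$, it consists of $N$ pieces at level $\delta$, where $N$ is geometric with parameter $q=\lambda_{\delta_0}/\lambda_\delta$. Let $\mathcal A_\delta$ be generated by the ordered list of the jumps $(u,x)$ with $u>\delta$. Then
\[
\Ez_0[m(S_0)|\mathcal A_\delta]=c_\delta^N,\qquad c_{\delta_0}=\frac{qc_\delta}{1-(1-q)c_\delta}.
\]
If $c_\delta<0$ for arbitrarily small $\delta$, then $|c_{\delta_0}|\le q\to0$, and the second identity forces $c_\delta=0$, a contradiction. So $c_\delta\ge0$ for small $\delta$. As $\delta\downarrow0$, the $\mathcal A_\delta$ increase to a $\sigma$-algebra that determines the path. By martingale convergence $m(S_0)\ge0$ a.s. Since $\delta_0$ is arbitrary, $m=1$ a.e. \qed

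\appendix

\section{Structure of weights}\label{s.weights}
Here we prove Proposition~\ref{p.weight}. Let $\sP_h$ be the semigroup of $Y$, and give $Y$ its usual filtration. By martingale representation, martingales in this filtration jump only when $Y$ does. The L\'evy exponent of $Y$ is $\psi(k_0,k)=\log(1-\mathrm ik_0+|k|^2/4)$, so
\begin{equation}\label{e.sector}
|\psi|\le\operatorname{Re}\psi+\pi/2 .
\end{equation}
Recall that $v\ge0$ is $1$-excessive if $e^{-h}\sP_hv\uparrow v$ as $h\downarrow0$. Minima of such functions are $1$-excessive, and for bounded $v$ the process $v(Y)$ is a.s.\ c\`adl\`ag \cite[Section~II.2]{BG68}. The next lemma is a form of the known fact that a sector condition like \eqref{e.sector} implies Hunt's hypothesis \cite{Kan76,Sil77}. We include a direct proof.

\begin{lemma}\label{l.regular}
If $v$ is bounded, Borel and $1$-excessive, then a.s.\ $v(Y)$ is continuous at every time at which $Y$ is continuous.
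\end{lemma}

\begin{proof}
In this proof, hats denote unitary Fourier transforms. Let $f$ be a positive multiple of a Gaussian density on $\R^3$, and let $u_0=\int_0^\infty e^{-h}\sP_hf\,\d h$. This function is positive, continuous and $1$-excessive. Taking large multiples, we see that it suffices to treat $u=v\wedge u_0\in L^2(\R^3)$. Since $u-e^{-h}\sP_hu\ge0$ and $u\le u_0$,
\[
\tfrac1h\ip{u-e^{-h}\sP_hu,u}\le\tfrac1h\ip{u-e^{-h}\sP_hu,u_0}\le\int|1+\psi|\,|\hat u|\,|\hat u_0|\le\|u\|_2\|f\|_2 .
\]
Fatou's lemma gives $\int\operatorname{Re}\psi\,|\hat u|^2<\infty$, and then $\int|\psi|\,|\hat u|^2<\infty$ by \eqref{e.sector}. Let $\mathbb Q=\int\d z\,\Pz_z$. By dominated convergence,
\[
\mathbb Q\sum_{j=1}^n\big(u(Y_{j/n})-u(Y_{(j-1)/n})\big)^2=2n\int(1-\operatorname{Re}e^{-\psi/n})|\hat u|^2
\longrightarrow\iint\big(u(z+y)-u(z)\big)^2\,\Pi(\d y)\,\d z .
\]
By Fatou's lemma, the limit bounds the integral of the sum of all squared jumps of $u(Y)$ on $(0,1]$. By the compensation formula, it equals the integral of the same sum taken only over the jump times of $Y$. So there are no other jumps, $\mathbb Q$-a.e. The Markov property and the existence of transition densities extend this to every $\Pz_z$.
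\end{proof}

Fix a Borel version of the weight $m$, exactly translation invariant if $m$ is invariant. Every gap contains a rational time, so by (Y1), $m$ is a.s.\ multiplicative when a piece of $Y$ is cut at a jump time.

\subsection*{Step 1: Endpoints}
We claim that for a.e.\ nonempty $S$,
\begin{equation}\label{e.inner}
m(S)=\inf_{0<\sigma<\sigma'<L}m(Y[\sigma,\sigma']).
\end{equation}
Consider the monotone limits $q=\lim_{\sigma\downarrow0}m(Y[0,\sigma])$ and $m^\circ(S)=\lim_{\sigma\downarrow0}m(Y[\sigma,L])$. By Blumenthal's law, $q=q(Y_0)$ for a Borel function $q$, so $m(S)=q(Y_0)m^\circ(S)$. Let $\sigma_\delta$ be the first jump of $\tau$ larger than $\delta$. On $\{\sigma_\delta<L\}$, (Y1) gives
\[
m(Y[\sigma_\delta,L])=q(Y_{\sigma_\delta})\,m^\circ(Y[\sigma_\delta,L]).
\]
As $\delta\to0$, both $m(Y[\sigma_\delta,L])$ and $m^\circ(Y[\sigma_\delta,L])$ tend to $m^\circ(S)$, by monotonicity. The increment $Y_{\sigma_\delta}-Y_0$ tends to $0$ and is independent of $Y_0$, so $q(Y_{\sigma_\delta})\to q(Y_0)$ in measure. Hence $m^\circ=qm^\circ=m$. Since $\nu$ is invariant under $S\mapsto-S$, the same holds at the last point, and \eqref{e.inner} follows.

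\subsection*{Step 2: A multiplicative functional}
Define
\[
M_\ell=\lim_{\sigma'\downarrow\ell}\,\lim_{\sigma\downarrow0}\,m(Y[\sigma,\sigma']),\qquad\ell\ge0,
\]
with limits taken strictly from the right. This process is adapted, decreasing and right-continuous. Let $\vartheta_\ell$ be the shift of the path. For every $z$, $\Pz_z$-a.s., multiplicativity gives
\[
M_{\ell+r}=M_\ell\cdot M_r\circ\vartheta_\ell\quad\text{for all }\ell,r\ge0,\qquad
\lim_{h\downarrow0}M_{\ell-h}\circ\vartheta_h=M_\ell\quad\text{for all }\ell>0 .
\]
In particular $M_0\in\{0,1\}$. By \eqref{e.inner}, $m(S)=M_{L-}=M_L$ for a.e.\ $S$. Put
\[
w(z)=\Ez_z\int_0^\infty e^{-\ell}M_\ell\,\d\ell,\qquad v=1-w,\qquad U=\{w>0\}.
\]
The two identities above show that $v$ is $1$-excessive. By Blumenthal's law, $M_0=\one_U(Y_0)$ a.s. So $M_\ell=0$ a.s.\ at any stopping time $\ell$ with $Y_\ell\notin U$. By the optional section theorem, $M$ vanishes from the time $R=\inf\{\ell\ge0:Y_\ell\notin U\}$ on.

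Let $\Psi_\ell=e^{-\ell}w(Y_\ell)$. By the Markov property,
\begin{equation}\label{e.mart}
M_\ell\Psi_\ell+\int_0^\ell e^{-r}M_r\,\d r\quad\text{is a martingale.}
\end{equation}
We claim that $(M_\ell-M_{\ell-})\Psi_\ell=0$ for all $\ell>0$. Where $Y$ is continuous, so are this martingale and $\Psi$, by Lemma~\ref{l.regular}, and the claim follows. At a jump time $\sigma$, apply \eqref{e.inner} to the pieces on both sides of $\sigma$. This gives $M_\sigma=M_{\sigma-}\cdot M_0\circ\vartheta_\sigma=M_{\sigma-}\one_U(Y_\sigma)$, and the claim follows again.

\subsection*{Step 3: Identifying $M$}
Write the Doob--Meyer decomposition of the bounded supermartingale $e^{-\ell}v(Y_\ell)$ as a martingale minus a predictable increasing process $C$. Since $Y$ does not jump at predictable times, Lemma~\ref{l.regular} shows that $C$ is continuous. Integrating by parts in \eqref{e.mart}, we find that $\int M\,\d C+\int\Psi\,\d M$ is a local martingale. It is continuous by Step~2 and has finite variation, so it vanishes.

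On $[0,R)$ we have $\Psi>0$. Its left limits are positive there too: at continuity times of $Y$ by Lemma~\ref{l.regular}, and at jump times by (Y2), applied to the countable predictable set $\{\ell\le R:\Psi_{\ell-}=0\}$. So $\Psi$ is bounded below on compact subsets of $[0,R)$, and
\begin{equation}\label{e.M}
M_\ell=\one\{\ell<R\}\exp\Big(-\int_0^\ell\frac{\d C_r}{\Psi_r}\Big).
\end{equation}
In particular $\{m>0\}=\{L<R\}=\{S\subset U\}$ a.e.

Let $f_h=(v-e^{-h}\sP_hv)/h\ge0$, and start $Y$ from a law equivalent to Lebesgue measure. Because $C$ is continuous, Meyer's theorem on approximate Laplacians \cite[Chapter~VII, \S1]{DM82} states that $\int_0^\ell e^{-r}f_h(Y_r)\,\d r\to C_\ell$ in $L^1$ as $h\to0$, for each $\ell$. Along a sequence $h_n$, this holds a.s.\ for all $\ell$. For $\ell<R$, the function $1/\Psi$ is bounded on $[0,\ell]$ with countably many discontinuities. So the integral in \eqref{e.M} is the limit of $\int_0^\ell c_n(Y_r)\,\d r$, where $c_n=f_{h_n}/w$ on $U$ and $c_n=0$ elsewhere. This proves the formula in Proposition~\ref{p.weight}.

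Since $w(Y)$ is right-continuous, $U\subset U^*$. If $m$ takes values in $\{0,1\}$, then $m=\one\{S\subset U\}$ a.e. For $z\in U^*$, (Y1) and (Y2) then give $M_0=1$ a.s.\ under $\Pz_z$, so $z\in U$. Thus $U$ is saturated. Finally, if $m$ is translation invariant, then $w$ is constant. If $w=0$, then $m=\one\{S=\emptyset\}$, which is the case $a=\infty$. Otherwise $\d C_r=ve^{-r}\,\d r$, and \eqref{e.M} gives $m=e^{-aL}$ with $a=v/w$. \qed

\begin{thebibliography}{GGH26}

\bibitem[Ber96]{Ber96} J. Bertoin. \emph{L\'evy Processes}. Cambridge University Press, 1996.

\bibitem[BG68]{BG68} R. M. Blumenthal and R. K. Getoor. \emph{Markov Processes and Potential Theory}. Academic Press, 1968.

\bibitem[CD25]{CD25} F. Caravenna and A. Donadini. Enhanced noise sensitivity, 2D directed polymers and Stochastic Heat Flow. arXiv:2507.10379, 2025.

\bibitem[CM24]{CM24} J. Clark and B. Mian. Continuum polymer measures corresponding to the critical 2d stochastic heat flow. arXiv:2409.01510, 2024.

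\bibitem[CSZ19]{CSZ19} F. Caravenna, R. Sun, and N. Zygouras. The Dickman subordinator, renewal theorems, and disordered systems. \emph{Electron. J. Probab.} 24, 2019.

\bibitem[CSZ23]{CSZ23} F. Caravenna, R. Sun, and N. Zygouras. The critical 2d Stochastic Heat Flow. \emph{Invent. Math.} 233, 2023.

\bibitem[CT25]{CT25} J. Clark and L.-C. Tsai. Conditional GMC within the stochastic heat flow. arXiv:2507.16056, 2025.

\bibitem[DM82]{DM82} C. Dellacherie and P.-A. Meyer. \emph{Probabilities and Potential B}. North-Holland, 1982.

\bibitem[EF16]{EF16} T. Ellis and O. N. Feldheim. The Brownian web is a two-dimensional black noise. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 52, 2016.

\bibitem[GGH26]{GGH26} S. Ganguly, V. Ginsburg, and Z. Himwich. Temperature chaos in directed polymers. arXiv:2607.18194, 2026.

\bibitem[GQT21]{GQT21} Y. Gu, J. Quastel, and L.-C. Tsai. Moments of the 2D SHE at criticality. \emph{Probab. Math. Phys.} 2, 2021.

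\bibitem[GT25]{GT25} Y. Gu and L.-C. Tsai. Stochastic heat flow is a black noise. arXiv preprint, June 2025.

\bibitem[HP24]{HP24} Z. Himwich and S. Parekh. The directed landscape is a black noise. arXiv preprint, 2024.

\bibitem[Kan76]{Kan76} M. Kanda. Two theorems on capacity for Markov processes with stationary independent increments. \emph{Z. Wahrsch. Verw. Gebiete} 35, 1976.

\bibitem[Lie09]{Lie09} V. Liebscher. Random sets and invariants for (type II) continuous tensor product systems of Hilbert spaces. \emph{Mem. Amer. Math. Soc.} 199, 2009.

\bibitem[Rud79]{Rud79} D. J. Rudolph. An example of a measure preserving map with minimal self-joinings, and applications. \emph{J. Analyse Math.} 35, 1979.

\bibitem[Sil77]{Sil77} M. L. Silverstein. The sector condition implies that semipolar sets are quasi-polar. \emph{Z. Wahrsch. Verw. Gebiete} 41, 1977.

\bibitem[SS11]{SS11} O. Schramm and S. Smirnov. On the scaling limits of planar percolation. \emph{Ann. Probab.} 39, 2011.

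\bibitem[Tsa24]{Tsa24} L.-C. Tsai. Stochastic heat flow by moments. arXiv:2410.14657, 2024.

\bibitem[Tsi04]{Tsi04} B. Tsirelson. Nonclassical stochastic flows and continuous products. \emph{Probab. Surv.} 1, 2004.

\bibitem[TV98]{TV98} B. Tsirelson and A. Vershik. Examples of nonlinear continuous tensor products of measure spaces and non-Fock factorizations. \emph{Rev. Math. Phys.} 10, 1998.

\end{thebibliography}

\end{document}
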